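# Sampling sparse random spin systems up to the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Statistical physics predicts that local dynamics can equilibrate a spin system on a sparse random graph up to the reconstruction threshold of the limiting tree. We prove that sampling up to this threshold is possible for a broad class of models. The algorithm inserts the interactions one at a time and runs Glauber dynamics after each insertion. It reaches any inverse-polynomial total variation error in polynomial time. The result covers diluted spin glasses, antiferromagnetic Potts models and max-XORSAT on Erdős–Rényi and random regular graphs, and the hard-core model on random regular graphs. A variant handles hard constraints such as NAE-SAT. For the Viana–Bray model we also prove that plain Glauber dynamics mixes in polynomial time from Gibbs-typical starting points whenever $d\tanh^2\beta<1$.

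## 1. Introduction

Liu, Mohanty, Rajaraman and Wu [19] proved rapid mixing for the Viana–Bray spin glass on $G(n,d/n)$ when $\beta\le(0.17-o_d(1))/\sqrt d$. They conjectured that the true threshold is $d\tanh^2\beta=1$, the reconstruction threshold of the Poisson tree. This is one case of a general prediction [17, 20, 21] that reconstruction marks the limit of efficient equilibration on sparse random graphs. We reach that limit, with no assumption of large degree, arity or alphabet.

### 1.1 Setting

Fix $q,k\ge2$ and a positive probability vector $\pi$ on $[q]$. A *model* is a finitely supported law of a function $\psi:[q]^k\to[0,\infty)$. The law is invariant under permuting the arguments and satisfies three conditions.

- **(S)** $\mathbb E_{x\sim\pi^k}[\psi(x)\mid x_i]=1$ for every $\psi$ and $i$.
- **(B)** $\mathbb E_\psi\mathbb E_{x\sim\nu^k}\psi(x)\le1$ for every probability vector $\nu$.
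- **(I)** Either $q=2$, or $\pi$ is uniform and the law of $\psi$ is invariant under a 2-transitive group of permutations of $[q]$.

(S) and (B) are versions of the usual symmetry and balance conditions [8]. The model is *soft* if $\psi>0$. A factor graph $G$ is a list of factors $a$, each with a type $\psi_a$ and a $k$-tuple of vertices. Put
$$w_G(\sigma)=\prod_v\pi(\sigma_v)\prod_a\psi_a(\sigma),\qquad Z_G=\sum_\sigma w_G(\sigma),\qquad \mu_G=w_G/Z_G .$$

The diluted $k$-spin glass, or max-XORSAT, has $\psi=1\pm\tanh(\beta)x_1\cdots x_k$ with a fair sign. The case $k=2$ is the Viana–Bray model. Other examples are antiferromagnetic Potts models, max-LINSAT with independent uniform nonzero coefficients and uniform offsets, graph and hypergraph colouring, and NAE-SAT.

The hard-core model on a $d$-regular graph also fits. Write the fugacity as $\lambda=\alpha(1-\alpha)^{d-1}/(1-2\alpha)^d$ with $0<\alpha<1/2$. Take $\pi=\mathrm{Bernoulli}(\alpha)$ and $\psi(s,t)=1-(s-\alpha)(t-\alpha)/(1-\alpha)^2$. On subgraphs, this gives hard-core models with degree-dependent fugacities.

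**The random graph.** Give each $v\in[n]$ a number $d_v$ of *slots*, with $k$ dividing $\sum_v d_v$. Assume that, for a random variable $\mathbf d$ with positive mean,
$$\frac1n\sum_v e^{cd_v}\to\mathbb E e^{c\mathbf d}<\infty\quad\text{for every }c. \tag{1}$$
In particular $\max_v d_v=o(\log n)$. Order the slots uniformly at random, cut the list into blocks of $k$, and make each block a factor with an independent type.

**Reconstruction.** Let $\mathbb P(\mathbf d^*=j)=(j+1)\mathbb P(\mathbf d=j+1)/\mathbb E\mathbf d$. In the limiting tree $\mathbb T$, each vertex has an independent $\mathbf d^*$ number of child factors, and each factor has $k-1$ children. The root spin $\sigma_o$ has law $\pi$. Given a parent spin $s$, the children of a factor have law $\psi(s,\cdot)\pi^{k-1}$.

Let $\phi(s)=(e_s-\pi)/\sqrt2\in\mathbb R^q$, so that $|\phi|\le1$. *Non-reconstruction* means
$$\mathbb E\,\big|\mathbb E[\phi(\sigma_o)\mid\mathbb T,\ \text{spins at depth }R]\big|\to0\qquad(R\to\infty).$$
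For mean-zero $f,g:[q]\to\mathbb R^q$, put $(f,g)=\pi(f\cdot g)/\pi(|\phi|^2)$. Define
$$\phi^\psi(t)=\mathbb E_{x\sim\pi^k}[\psi(x)\phi(x_1)\mid x_2=t],\qquad \lambda_2=\mathbb E(\phi^\psi,\phi^\psi),\qquad \kappa=(k-1)\,\mathbb E[\mathbf d^*]\,\lambda_2 .$$
Non-reconstruction forces $\kappa\le1$, by the Kesten–Stigum bound [16]. We assume $\kappa<1$. In the examples above this is automatic strictly below the reconstruction threshold.

### 1.2 Results

*Annealed Glauber dynamics* starts from $\sigma\sim\pi^n$ with no factors. It inserts the factors in uniformly random order. After each insertion it performs $t$ single-site heat-bath updates for the current graph. In the hard-core model, if a new edge has both endpoints occupied, they are first vacated.

**Theorem 1.** *Consider a soft model with degrees satisfying (1), or the hard-core model with all degrees equal to $d$. Assume non-reconstruction and $\kappa<1$. For every $p$ there is a $C$ such that, for $t\ge n^C$ and large $n$, the output law $\nu_G$ of annealed Glauber dynamics satisfies*
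$$\mathbb E\,\|\nu_G-\mu_G\|_{\rm TV}\le n^{-p}.$$

Conditioning on simplicity costs a constant factor. Erdős–Rényi graphs are covered by conditioning on their degrees, which satisfy (1) in probability. With the Ising reconstruction threshold from [11], we obtain the following.

**Corollary 2.** *Fix $p$. With high probability over the instance, annealed Glauber dynamics samples to total variation error $n^{-p}$ in polynomial time for:*

1. *the Viana–Bray and antiferromagnetic Ising models, on $G(n,d/n)$ when $d\tanh^2\beta<1$, and on random $d$-regular graphs when $(d-1)\tanh^2\beta<1$;*
2. *the hard-core model on random $d$-regular graphs, for every $d\ge3$ and every fugacity below the reconstruction threshold $\lambda_r(d)$;*
3. *antiferromagnetic Potts models, max-XORSAT and max-LINSAT, on regular or Erdős–Rényi instances, at every $\beta$ below the reconstruction threshold.*

The next result allows arbitrary zeros in $\psi$.

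**Theorem 3.** *Take any model. Let each ordered $k$-tuple of distinct vertices independently carry $\mathrm{Poisson}(d/(kn^{k-1}))$ factors. Assume non-reconstruction and $\kappa<1$ for $\mathbf d^*=\mathrm{Poisson}(d)$. There is a polynomial-time algorithm whose output law satisfies*
$$\mathbb E\big[Z_G\,\|\nu_G-\mu_G\|_{\rm TV}\big]=O(1/\log n).$$
*In particular, for graph colouring ($q\ge3$), hypergraph colouring and NAE-SAT ($k\ge3$) below the reconstruction threshold, it samples solutions to error $o(1)$ with high probability over simple random instances.*

The last result needs no annealing.

**Theorem 4.** *Let $P$ be Glauber dynamics for the Viana–Bray measure $\mu$ on $G(n,d/n)$, with $d\tanh^2\beta<1$. There are $C,c>0$ such that, with high probability, for all $t\ge1$,*
$$\sum_\sigma\mu(\sigma)\,\|P^t(\sigma,\cdot)-\mu\|_{\rm TV}\le n^Ct^{-c}.$$

Thus the chain mixes in polynomial time from all starting points outside a set of Gibbs mass $n^{-p}$. It also mixes in polynomial time from every initial law of polynomially bounded density.

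We do not prove mixing from the worst starting point, so that form of the conjecture in [19] remains open. We prove no lower bounds above the threshold. The exponents in our running times are large and depend on the parameters.

### 1.3 Previous results

**Spin glasses.** Anari, Koehler and Vuong [3] proved rapid mixing on random regular graphs for $\beta$ up to about $0.295/\sqrt{d-1}$. Efthymiou and Zampetakis [10] refined the method of [19] and treated unbounded couplings. These results hold from every starting point but stop a constant factor short of the threshold. For the dense Sherrington–Kirkpatrick model, a spectral gap for all $\beta<1$ was obtained recently [22].

**The hard-core model.** Rapid mixing on random regular graphs was known for $\lambda=O(1/\sqrt d)$ [6, 13], whereas $\lambda_r(d)=(\log d)^{2+o(1)}$ [5]. Chen, Wang and Zhang [7] approximate hard-core and Potts partition functions throughout the replica symmetric phase. Theirs is a counting result, and the usual reduction from sampling to counting does not preserve the random ensemble.

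**Max-LINSAT.** Jordan, Nguyen and Zhou [15] gave a quantum sampler up to reconstruction and asked for a matching guarantee for Glauber dynamics. Augustino et al. [4] conjectured that an efficient classical sampler exists in this range. Corollary 2 provides one for independent coefficients, and hence for all of max-XORSAT.

**Constraint satisfaction.** Efthymiou [9] samples general symmetric models by inserting factors one at a time, under a uniqueness-type condition. Very recently, Galanis and Zhang [12] obtained a sampler for colourings of $G(n,d/n)$ down to non-reconstruction. We claim no priority for that case. Theorem 3 treats the whole class of models.

### 1.4 The idea

To insert a factor accurately, the dynamics must forget the spins at its vertices to precision $n^{-p}$. Resampling tree-like neighbourhoods gives only a fixed power of $n$, which can be very small.

We instead apply the cavity method to a norm that measures what the dynamics still remembers at time $\tau$. Deleting a vertex changes the Dirichlet form by a factor depending only on its degree. So one step of the tree recursion costs a constant factor in time and gains a constant factor in the norm. Each step uses only the exchangeability of the random graph. We can therefore iterate $C\log n$ times for any $C$, far beyond the tree-like radius.

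## 2. A relaxation norm

Functions take values in Euclidean spaces. Constants $C$ may change from line to line, and $n$ is large.

Let $w$ be a nonnegative measure on a finite set. Let $\mathcal E(g)=\frac12\sum c(\sigma,\sigma')|g(\sigma)-g(\sigma')|^2$, with $c\ge0$ symmetric. Define
$$\|f\|=\sup\{w(f\cdot g):\ w(|g|^2)+\mathcal E(g)\le1\}.$$
This seminorm decreases when $\mathcal E$ increases.

Consider the walk that, at $\sigma$, stops or moves to $\sigma'$ with probabilities proportional to $w(\sigma)$ and $c(\sigma,\sigma')$. Let $Q(\sigma,\cdot)$ be the law of its stopping point. Set $Qf=0$ on communicating classes of zero mass. Conditioning on the first step gives
$$w(g\cdot Qf)+\mathcal E(g,Qf)=w(g\cdot f). \tag{2}$$
Hence $Q$ is $w$-reversible, and
$$\|f\|^2=w(f\cdot Qf)=w(|Qf|^2)+\mathcal E(Qf). \tag{3}$$
The definition gives $2w(|g|^2)\le\|g\|^2+w(|g|^2)+\mathcal E(g)$. Therefore
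$$\sum w(\sigma)Q(\sigma,\sigma')|g(\sigma)-g(\sigma')|^2=2w(|g|^2)-2\|g\|^2\le2\mathcal E(g). \tag{4}$$

**Lemma 5 (cavity inequality).** *Let $(w,\mathcal E)$ live on $[q]^V$ and $(w',\mathcal E')$ on $[q]^{V\setminus v}$. Let $aw'$ and $bw'$ be the marginals of $w$ and $fw$. Suppose each $g$ has an associated function $\bar g$ of $\sigma_{V\setminus v}$ with*
$$\mathcal E'(\bar g)\le c_1\mathcal E(g),\qquad w(|g-\bar g|^2)\le c_2\mathcal E(g).$$
*Then, with $0/0=0$,*
$$\|f\|\le\big(1+4c_1\|a\|_\infty+2c_2\big)^{1/2}\,w'\!\left(\frac{|Q'b|^2}{Q'a}\right)^{1/2}+c_1^{1/2}\|b\|'+\big(c_2\,w(|f|^2)\big)^{1/2}.$$

*Proof.* Let $w(|g|^2)+\mathcal E(g)\le1$. By (2),
$$w(f\cdot g)=w'(Q'b\cdot\bar g)+\mathcal E'(Q'b,\bar g)+w(f\cdot(g-\bar g)).$$
Cauchy–Schwarz and (3) bound the last two terms as claimed. The first is at most $w'(|Q'b|^2/Q'a)^{1/2}\,w'(|\bar g|^2Q'a)^{1/2}$. By reversibility,
$$w'(|\bar g|^2Q'a)=\sum a(\sigma)w'(\sigma)Q'(\sigma,\sigma')|\bar g(\sigma')|^2 .$$
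By the triangle inequality and (4), the square root of this sum is at most
$$w(|g|^2)^{1/2}+\big(\sqrt{c_2}+\sqrt{2c_1\|a\|_\infty}\big)\mathcal E(g)^{1/2}.$$
Apply Cauchy–Schwarz once more. ∎

From here through Section 5, the model is as in Theorem 1. We take
$$w=\mu_G,\qquad \mathcal E=\tau\mathcal D_G,\qquad \mathcal D_G(g)=\sum_u\mu_G(\mathrm{Var}_u\,g).$$
Here $\mathrm{Var}_u$ is the variance conditional on the spins off $u$, and $\tau\ge1$ is the *speed*. Then $Q$ runs Glauber dynamics at rate $\tau$ per vertex for an $\mathrm{Exp}(1)$ time. Write $f^\circ=f-\mu_G(f)$, so $\|f^\circ\|\le\|f\|$.

**Lemma 6 (comparison).** *Obtain $G'$ from $G$ by deleting $s$ factors, and possibly a vertex $v$ all of whose factors were deleted. Let $A$ be the product of the deleted factors, averaged over $\sigma_v\sim\pi$. Let $r$ be the map that gives $v$ a fixed spin. In the hard-core model, $r$ leaves $v$ vacant and vacates the endpoints of all violated edges. With $\bar g=g\circ r$,*
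$$\mathcal D_{G'}(\bar g)+\mu_G(|g-\bar g|^2)\le C^{s+1}\mathcal D_G(g).$$
*Both $Q'A$, on the support of $\mu_{G'}$, and $\mu_{G'}(A)=Z_G/Z_{G'}$ lie in $[C^{-s-1},C^{s+1}]$.*

*Proof.* On the support of $\mu_G$, the function $g-\bar g$ is a difference in the coordinate $v$ alone. The fixed spin has conditional probability at least $C^{-s-1}$. This bounds the second term.

In a soft model, $\mu_G$ and $\pi\otimes\mu_{G'}$ are within a factor $C^s$, and so are their Dirichlet forms. Also $C^{-s}\le A\le C^s$. This proves the soft case.

In the hard-core model, let $U$ be the set of endpoints of deleted edges. The map $r$ sends a move outside $U$ to a valid move. For a move inside $U$, join the two images by emptying $U$ and refilling it. Path lengths, weight ratios and congestion are all at most $C^{s+1}$, which gives the comparison.

Finally, an update vacates its vertex with probability bounded below, whatever the neighbouring spins are. So $U$ is empty at the stopping time with probability at least $C^{-s-1}$. On that event $A\ge C^{-s-1}$. Averaging $Q'A$ bounds $\mu_{G'}(A)$. ∎

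For an index set $T$, put $\phi_T=\bigotimes_{u\in T}\phi(\sigma_u)$. The Hoeffding decomposition under $\pi^I$ writes any function $h$ of spins indexed by $I$ as
$$h=\sum_{T\subseteq I}L_T\phi_T,\qquad \|L_T\|_{\rm op}\le C^{|I|}\|h\|_\infty, \tag{5}$$
with linear maps $L_T$. We call $|T|$ the *order* of a term. The identity remains valid when several indices refer to the same vertex.

## 3. What non-reconstruction provides

A *state* is a pair $(V,i)$, where $V\subseteq[n]$, $|V|\ge n-\log^2n$ and $ki\le\Lambda:=\sum_{v\in V}d_v$. Order the slots of $V$ uniformly. The first $ki$ positions form the factors of $G=G_i$, and the remaining slots are *free*. All estimates are uniform over states.

Fix $R$ and $M$. The *ball* of a slot $s$ is the radius-$R$ ball around its vertex, after deleting the factor that occupies $s$, if there is one. The ball is *tame* if it is a tree and all its vertices have $d_v\le M$.

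For a tame ball, let $\epsilon_s(\sigma)$ be the norm of the conditional mean of $\phi$ at the centre. This mean is computed on the tree, given the spins of $\sigma$ at depth $R$. For other balls put $\epsilon_s=1$. Given $\delta$, call $s$ *bad* if $\epsilon_s>\delta$. Let $\mathcal B$ be the set of configurations with more than $\delta\Lambda$ bad slots.

**Lemma 7.** *For every $\delta\in(0,1)$ there are $R,M,c>0$ with $\mathbb E\,\mu_G(\mathcal B)\le e^{-cn}$.*

*Proof.* We use planting, following Achlioptas and Coja-Oghlan [1].

*Step 1: $\mathbb E\,w_G(\mathcal B)\le e^{-cn}$.* Fix $\sigma$, colour each slot by the spin of its vertex, and let $\nu$ be the colour frequencies. The colour sequence of a uniform ordering is an i.i.d. $\nu$ sequence conditioned to have frequencies $\nu$. That event has probability at least $(\Lambda+1)^{-q}$.

Now weight by $\prod_a\psi_a$. The joint law of the types and colours of the factors is at most $(\Lambda+1)^q$ times the product measure with marginals $\mathbb P(\psi)\psi(x)\nu^k(x)$. By (B), these marginals have mass at most one. The same argument, applied to the free slots of $G_h$, gives
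$$\mathbb E[Z_{G_i}\mid G_h]\le(\Lambda+1)^qZ_{G_h}\qquad(h\le i). \tag{6}$$

Draw $\sigma\sim\pi^V$. By Hoeffding's inequality, for any fixed $\zeta>0$, the following hold outside weighted mass $e^{-cn}$.

- We have $|\nu-\pi|\le\zeta$.
- The number of vertices of each colour and each degree at most $M$ is within $\zeta n$ of its mean.
- The number of factors of type $\psi$ and colouring $x$ is within $C\zeta n$ of $i\,\mathbb P(\psi)\psi(x)\pi^k(x)$.

Given $\sigma$, the types and the colour sequence, slots are assigned to positions uniformly within each colour. Explore the ball of a uniform slot, stopping at any degree above $M$. By (S), this is the broadcast process on $\mathbb T$ with each factor retained independently with probability $ki/\Lambda$. The total variation error is $O_{R,M}(\zeta)+o(1)$.

Thinning the tree only reduces information about the root. So the expected fraction of bad slots is at most $\delta/2$ if we take $R$ large, then $M$ large, then $\zeta$ small. A transposition changes the number of bad slots by $O_{R,M}(1)$, because tame balls have bounded degrees. Azuma's inequality finishes Step 1.

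*Step 2: $\mathbb EZ_G\ge e^{-o(n)}$.* Fix $\sigma$ with $\nu=\pi+o(1)$. Consider the law under which factors have i.i.d. types and colours from $\mathbb P(\psi)\psi(x)\pi^k(x)$, and free positions have i.i.d. colours from $\pi$. Then $\mathbb E\prod_a\psi_a(\sigma)$ is at least the probability, under this law, that the colour frequencies equal $\nu$.

By (S), typical frequencies are $\pi+o(1)$. They can be corrected to $\nu$ by $o(n)$ recolourings, each changing the probability by a bounded factor. In the hard-core model, recolour free positions or switch edges between $00$ and $01$. Each outcome has $e^{o(n)}$ preimages, so the probability is $e^{-o(n)}$.

*Step 3: $\mathbb E\log Z_G\ge-o(n)$.* Fix $\zeta>0$. Each factor changes $\log Z$ by $O(1)$, by Lemma 6. At a cost of $O(\zeta n)$, we may assume that at least $\zeta\Lambda$ slots are free.

Apply Step 1 with $\delta=\zeta^2$, and call $G_h$ *flat* if $\mu_{G_h}(\mathcal B)\le\zeta$. The $k$ slots of the next factor $e$ have disjoint balls with probability $1-o(1)$. If none is bad, the conditional mean of $\psi_e$ given the boundaries of these balls is $1+O(\zeta^2)$. Hence $\mathbb E_e|\mu_{G_h}(\psi_e)-1|\le C\zeta$ for flat $G_h$, and
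$$\mathbb E[Z_{G_{h+1}}^2\mid G_h]\le(1+C\zeta)Z_{G_h}^2 .$$

Let $\tilde Z=Z_{G_i}\mathbf 1\{G_h\text{ is flat for all }h<i\}$. Then $\mathbb E\tilde Z^2\le e^{C\zeta n}$. Steps 1 and 2 and (6) give $\mathbb E\tilde Z\ge e^{-o(n)}$. By Paley–Zygmund, $Z_G\ge e^{-o(n)}$ with probability at least $e^{-C\zeta n}$. Azuma's inequality for $\log Z_G$ now gives $\mathbb E\log Z_G\ge-C\sqrt\zeta\,n$. Let $\zeta\to0$.

Finally, with $c$ from Step 1,
$$\mathbb E\mu_G(\mathcal B)\le\mathbb P(Z_G<e^{-cn/2})+e^{-cn/2}.$$
The probability is exponentially small by Step 3 and Azuma's inequality. ∎

Let $N=k\lceil\log n\rceil$. A state is *rooted* if it has at least $N$ free positions. We designate $N$ of them as *roots*. The roots are exchangeable, and the spin at a root is the spin of its vertex.

The next lemma shows that each additional root in a test function contributes a small factor, even under a reweighting.

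**Lemma 8.** *Fix $\delta\in(0,1)$ and $r>0$, and let $\tau\ge n^{3r}$. Let $I,S$ be disjoint sets of roots with $|I|\le N/2$. Let $h$ be a function of the spins at $I$ with $|h|\le1$. Let $\xi\in[0,1]$ depend on $G$, $\sigma$ and the locations of the roots in $I$. Then*
$$\mathbb E\,\mu_G\big(\xi\,|Q(h\otimes\phi_S)|\big)\le\delta^{|S|}\,\mathbb E\,\mu_G(\xi)+n^{-r}.$$

*Proof.* Apply Lemma 7 with a small parameter $\delta'\le\delta/4$. Call a root *isolated* if its ball is disjoint from the other roots' balls. Reset $\epsilon_u=1$ for non-isolated roots. We first show
$$\mathbb E\,\mu_G\Big(\sum_{\text{roots }u}\epsilon_u>\delta N/2\Big)\le n^{-2r}. \tag{7}$$

Reveal the roots and their balls one slot at a time. There are polylogarithmically many steps. Each hits a previously seen vertex with conditional probability at most $n^{-1+o(1)}$. With $j$ such collisions, at most $2j$ roots are non-isolated. So, except with probability $n^{-\omega(1)}$, at most $\delta N/8$ roots are non-isolated.

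It remains to bound the chance that $\delta N/8$ isolated roots are bad. If at least half the slots are free, the roots are a uniform sample of them. The chance is then at most $2^N(2\delta')^{\delta N/8}+e^{-cn}$.

Otherwise, group the roots into $N/k$ new factors, forming $G^+$. The event does not involve the roots' own spins. Its $\mu_G$-probability is therefore at most $C^N$ times its $\mu_{G^+}$-probability. (In the hard-core model, first vacate the roots.) The balls of isolated roots are unchanged, and the new factors are a uniform sample of the factors of $G^+$. Lemma 7 for $G^+$ gives the bound
$$C^N\big(2^N(2k\delta')^{\delta N/(8k)}+e^{-cn}\big),$$
with $C$ independent of $\delta'$. A small enough $\delta'$ proves (7).

Let $\Pi$ be conditional expectation given all spins outside the interiors of the tame isolated balls. These interiors are conditionally independent blocks of bounded size. Hence $\mu_G(|g-\Pi g|^2)\le C\mathcal D_G(g)$. For $f_S=h\otimes\phi_S$ we get
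$$\|f_S-\Pi f_S\|\le C\tau^{-1/2},\qquad |\Pi f_S|\le\prod_{u\in S}\epsilon_u .$$

By exchangeability, we may average the left side of the lemma over all sets $S$ of the given size outside $I$. Off the event in (7), Maclaurin's inequality bounds the average of $\prod_{u\in S}\epsilon_u$ by $\delta^{|S|}$. Now use
$$|Qf_S|\le Q|\Pi f_S|+|Q(f_S-\Pi f_S)|,$$
together with (3), (7) and the invariance of $\mu_G$ under $Q$. ∎

## 4. The cavity recursion

In a rooted state, let $x_j=\mathbb E\|\phi_T^\circ\|^2$, where $T$ is a set of $j$ roots.

**Proposition 9.** *For every $p$ there is a speed $\tau=n^{O(1)}$ at which $x_j=O(n^{-p})$ for all $1\le j\le N$, in every rooted state with $V=[n]$.*

### 4.1 The quantity that contracts

We choose constants in this order: a large integer $m$, a small $\varepsilon>0$, and then large $K$ and $\gamma$. In this section $C$ may depend on $m$ and $\varepsilon$, but not on $K$ or $\gamma$. Put
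$$J=\lfloor N/8\rfloor,\qquad \delta=\gamma^{-2},\qquad \eta=\gamma^{-2J}.$$
We require $\gamma^{-J}\le n^{-p}$. Choose a polynomial $\tau_0\ge1/\eta$ such that Lemma 8 holds with additive error $\eta$ at all speeds $\tau\ge\tau_0$.

For $1\le j\le J$, take disjoint root sets $I,S$ with $|I|=m$ and $|S|=j-1$. Define
$$f=\Big(\sum_{u\in I}\phi(\sigma_u)\Big)\otimes\phi_S,\qquad F_j=\mathbb E\|f^\circ\|^2,\qquad X=\max_{j\le J}\gamma^jF_j .$$
The sum over $m$ roots damps the global magnetization, which the plain tree recursion can amplify in antiferromagnetic models.

Let $\langle\cdot,\cdot\rangle$ be the positive semidefinite bilinear form associated with $g\mapsto\mathbb E\|g^\circ\|^2$. By (I), an invariant bilinear form on the mean-zero real functions on $[q]$ is unique up to scale. So there is a number $y_j$ such that, for mean-zero $g,g'$ and roots $u,u'\notin S$,
$$\langle g(\sigma_u)\otimes\phi_S,\ g'(\sigma_{u'})\otimes\phi_S\rangle=\begin{cases}x_j\,(g,g')&u=u',\\ y_j\,(g,g')&u\ne u'.\end{cases} \tag{8}$$
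Positivity gives $-x_j/(N-j)\le y_j\le x_j$. Thus
$$F_j=m(x_j-y_j)+m^2y_j\in[x_j,\ m^2x_j].$$
By (3) and Lemma 8, $x_j\le\delta^j+\eta$. Consequently
$$X\le C,\qquad x_j\le\gamma^{-j}X+C\eta\quad(1\le j\le N). \tag{9}$$

### 4.2 Deleting a vertex

Let $v$ be the vertex at one root $u_0\in I$. Delete $v$ and the $\Delta\le d_v-1$ factors that contain it. Also delete the last $d_v$ remaining factors, or all of them if fewer remain. This keeps at least $N$ slots free. Call the result $G'$, and let $\partial$ be the set of newly freed positions, so $|\partial|\le2kd_v$.

Let $\mathbb E'$ denote expectation conditional on $v$, the positions of its slots, and the deleted types. Under this conditioning the other slots are still uniformly ordered. So $G'$ is the graph of a rooted state. We choose its roots to include $\partial$ and the surviving members of $I\cup S$.

Give $G'$ speed $\tau\ge\tau_0$ and give $G$ speed $K\tau$. Primes refer to $G'$. Let $X'$ be the maximum of $X$ over the states that can arise.

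Let $\Psi$ be the product of the deleted factors. Put
$$A=\mathbb E_{\sigma_v\sim\pi}\Psi,\qquad b=\mathbb E_{\sigma_v\sim\pi}[f\Psi],\qquad z=\mu'(A),\qquad \tilde b=b-\mu_G(f)A .$$
The marginals of $\mu_G$ and $f^\circ\mu_G$ are $(A/z)\mu'$ and $(\tilde b/z)\mu'$. Since $\mu'(\tilde b)=0$, we have $\tilde b=b^\circ-\mu_G(f)A^\circ$, where functions on $G'$ are centred under $\mu'$.

Lemmas 5 and 6 give
$$\|f^\circ\|^2\le(1+\varepsilon)\,\mu'\big(\omega\,|Q'\tilde b|^2\big)+C^{d_v}\big(K^{-1}\|\tilde b\|'^2+\eta\big),\qquad \omega=\frac1{z\,Q'A}. \tag{10}$$
By Lemma 6 and the bound $|z-1|\le\mu'(|Q'(A-1)|)$,
$$\omega\le C^{d_v},\qquad \omega\le1+C^{d_v}\Big(|Q'(A-1)|+\mu'(|Q'(A-1)|)\Big). \tag{11}$$

Call the deletion *generic* if no factor contains $v$ twice and no other root of $I\cup S$ sits at $v$. In that case (S) shows that $A-1$ has only terms of order at least two. It also gives $b=b_1+b_2$, where
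$$b_1=\Big(\sum_{u\in I\setminus u_0}\phi(\sigma_u)+\sum_u g_u(\sigma_u)\Big)\otimes\phi_S$$
and $b_2$ has only terms of order at least $j+1$. The second sum runs over the $(k-1)\Delta$ positions freed from the factors at $v$. Each $g_u$ is distributed as $\phi^\psi$.

### 4.3 The linear term

Expand (B) to second order at $\nu=\pi$. This gives $\mathbb E[\psi(x)g(x_1)g(x_2)]\le0$ for every mean-zero real $g$. Hence $\mathbb E(\phi,g_u)\le0$. Also $(g_u,g_u)\le1$, since $g_u$ is a conditional expectation.

The state of $G'$ does not depend on the deleted types. Averaging over these types and using (8),
$$\mathbb E_{\rm types}\mathbb E'\|b_1^\circ\|'^2=\big(m-1+(k-1)\Delta\lambda_2\big)(x_j'-y_j')+\Theta\,y_j' .$$
Here $\Theta=\mathbb E(g,g)$ for $g=(m-1)\phi+\sum_ug_u$, so $0\le\Theta\le(m-1)^2+k^2\Delta^2$.

Compare this with $F_j'=m(x_j'-y_j')+m^2y_j'$. If $y_j'\ge0$, compare coefficients. If $y_j'<0$, drop the term $\Theta y_j'$ and use $|y_j'|=o(x_j')$. In both cases
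$$\mathbb E_{\rm types}\mathbb E'\|b_1^\circ\|'^2\le(1+o(1))\Big(1-\frac{1-(k-1)\Delta\lambda_2}{m}+\frac{k^2\Delta^2}{m^2}\Big)F_j' . \tag{12}$$

The vertex $v$ is chosen with probability proportional to $d_v$. So $(k-1)\lambda_2\mathbb E\Delta\le\kappa+o(1)$, and every exponential moment of $d_v$ is bounded. Fix $m$ so large that the prefactor in (12) has mean at most
$$\rho=1-\frac{1-\kappa}{2m}.$$
Then fix $\varepsilon$ with $(1+\varepsilon)^3\rho<1$.

### 4.4 The remaining terms

Write $\mathsf e$ for any quantity bounded by $C^{d_v}(\gamma^{-j-1}X'+\eta)$. First suppose the deletion is generic. By (5) and (9),
$$\mathbb E'\|b_2^\circ\|'^2\le\mathsf e,\qquad \mathbb E'\|A^\circ\|'^2\le C^{d_v}(\gamma^{-2}X'+\eta).$$

*Centring.* Since $|\mu_G(f)|\le m$ and $\mu_G(f)=\mu'(b)/z$, we have $|\mu_G(f)|^2\le C^{d_v}\mu'(|Q'b|)$. The function $b$ has the form $h\otimes\phi_S$, and $\|A^\circ\|'$ does not depend on the roots in $S$. Apply Lemma 8 with $\xi$ proportional to $\|A^\circ\|'^2$:
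$$\mathbb E'\big[|\mu_G(f)|^2\|A^\circ\|'^2\big]\le C^{d_v}\big(\delta^{j-1}\gamma^{-2}X'+\eta\big)\le\mathsf e . \tag{13}$$
Therefore $\mathbb E'\|\tilde b-b_1^\circ\|'^2\le\mathsf e$.

*The weight $\omega$.* Expand $b_1$ and $A-1$ by (5), and use (11). The quantity $\mu'((\omega-1)|Q'b_1^\circ|^2)$ is then at most $C^{d_v}$ times a sum of at most $C^{d_v}$ terms of the form
$$\mu'(\xi\,|Q'\phi_T|),\qquad T\subseteq\partial,\quad |T|\ge2 .$$
In each term, $\xi$ is $\frac14|Q'\phi_{S\cup\{u\}}^\circ|^2$ for some root $u$, or the $\mu'$-mean of that function.

Pick $u'\in T\setminus\{u\}$. Since $\xi$ does not depend on $u'$, Lemma 8 applies with $\{u'\}$ in place of $S$. Its size condition holds because $J+m+2kd_v\le N/2$. Each term therefore has expectation at most $\delta x_j'+\eta$, and their total is at most $\mathsf e$.

Substituting these bounds in (10), for generic deletions,
$$\mathbb E'\|f^\circ\|^2\le(1+\varepsilon)^3\,\mathbb E'\|b_1^\circ\|'^2+C^{d_v}\big((K^{-1}+\gamma^{-1})\gamma^{-j}X'+\eta\big). \tag{14}$$

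*Non-generic deletions.* Given $v$, these have probability $O(d_v^2N/n)$. Here $b=h\otimes\phi_{S'}$ up to reordering, where $S'$ consists of the roots of $S$ not at $v$. Thus $|S'|\ge j-d_v$. By (5), (9) and the argument for (13),
$$\mathbb E'\|\tilde b\|'^2\le C^{d_v}(\gamma^{d_v-j}X'+\eta).$$
By (10) and (11), these deletions contribute $o(1)(\gamma^{-j}X'+\eta)$ to $F_j$.

### 4.5 Iteration

Average (14), use (12), and multiply by $\gamma^j$. This gives
$$X\le\big((1+\varepsilon)^3\rho+C/K+C/\gamma+o(1)\big)X'+C\gamma^{-J}.$$
Choose $K$ and $\gamma$ so that the coefficient of $X'$ is at most some $\rho_1<1$.

Take $L=O(\log n)$ with $\rho_1^L\le n^{-p}$. Let $X_h$ be the maximum of $X$ at speed $\tau_0K^h$, over rooted states with $|V|\ge n-L+h$. Then $X_0\le C$ and $X_{h+1}\le\rho_1X_h+Cn^{-p}$. Hence $X_L=O(n^{-p})$. The speed $\tau_0K^L$ is polynomial, and (9) proves Proposition 9. ∎

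## 5. Proof of Theorem 1

Let $\mu_i=\mu_{G_i}$. Let $\mathcal K_i$ be the kernel applied after the $i$th insertion, including the hard-core repair. The output error is at most $\sum_i\|\mu_{i-1}\mathcal K_i-\mu_i\|_{\rm TV}$.

Let $i_*$ be the index at which exactly $N$ slots are free. Fix $i$ and put $h=\min(i-1,i_*)$. For $l\in\{i-1,i\}$, let $\Psi_l$ be the product of the factors of $G_l$ that are not in $G_h$. It is a function of $N$ roots of $G_h$.

Take a function $0\le\varphi\le1$, and let $g=\mathcal K_i\varphi$. Extend $g$ to the support of $\mu_h$ by the map $r$ of Lemma 6. The heat-bath kernel is positive semidefinite, so the spectral theorem gives $\mathcal D_{G_i}(g)\le n/t$. By Lemma 6, $\tau\mathcal D_{G_h}(g)\le1$ once $t\ge C^N\tau n$.

With norms taken in $G_h$,
$$|\mu_l(g)-\mu_h(g)|=\frac{|\mu_h(\Psi_l^\circ g)|}{\mu_h(\Psi_l)}\le C^N\|\Psi_l^\circ\|.$$
Since $\mu_i(g)=\mu_i(\varphi)$, it follows that
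$$\|\mu_{i-1}\mathcal K_i-\mu_i\|_{\rm TV}\le C^N\big(\|\Psi_{i-1}^\circ\|+\|\Psi_i^\circ\|\big).$$

By (5), the right side has expectation at most $C^N\max_j\sqrt{x_j}$. Here $C^N=n^{O(1)}$, with an exponent that does not depend on the accuracy chosen in Proposition 9. Choose that accuracy high enough and sum over the $O(n)$ insertions. ∎

## 6. Hard constraints: proof of Theorem 3

With general zeros, Lemma 6 fails. We allow temporary violations on small sets, use the unnormalized measure $w=w_G$, and do not centre. Let $B\ge2$ be an upper bound for all $\psi$.

Let factors arrive as a Poisson process, so that $G_s$ has density $s\le d$. Weighting by $\prod_a\psi_a(\sigma)$ gives another Poisson process, with intensities multiplied by $\psi_a(\sigma)$. The total mass is the exponential of the integral of $\psi_a(\sigma)-1$ against the intensity. By (B) this is at most $C$, since tuples with a repeated vertex form an $O(1/n)$ fraction.

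Thus $\mathbb E\,w_G(\cdot)$ is at most $C$ times the *planted law*, which draws $\sigma\sim\pi^n$ and then this Poisson process. In particular $\mathbb EZ_G\le C$. The same bounds hold after deleting a fixed set of vertices.

### 6.1 The hole walk

Fix a set $W$ of $N$ distinct root vertices and an integer $\ell$. A *hole* is a set $U$ of at most $\ell$ vertices, each connected component of which meets $W$. Two vertices are adjacent if they share a factor.

Let $w_U$ be $w_G$ with the factors meeting $U$ omitted. Let $E_U$ average the spins in $U$ under $\pi$. Define
$$\mathcal E(g)=K^\ell\sum_{U\text{ hole}}w_U(|g-E_Ug|^2).$$
The corresponding walk stops with weight $w_G(\sigma)$. With weight $K^\ell w_U(\sigma)$ it redraws the spins in $U$ from $\pi$.

A hole is specified by a subset of $W$ and a plane forest of at most $\ell$ factors with marked positions. There are $C^{N+\ell}$ shapes, and each has at most $C^\ell$ realizations in expectation. So the expected number of holes is at most $C^{N+\ell}$. This also holds under the planted law, whose intensities are at most $B$ times larger.

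Whether $U$ is a hole is independent of $w_U(1)$. Summing the first-step equation for the mean duration of the walk therefore gives
$$\mathbb E\,w_G(\text{mean duration})\le\mathbb E\Big[Z_G+K^\ell\sum_Uw_U(1)\Big]\le K^\ell C^{N+\ell}. \tag{15}$$

**Proposition 10.** *There are a constant $K$ and $N,\ell=O(\log n)$ such that $\mathbb E\|\phi_T\|^2=O(1/n)$ for all $T\subseteq W$ with $1\le|T|\le k$, uniformly in $s\le d$.*

*Proof.* Define $x_j,y_j,F_j,X$ as in Section 4, without centring and with $J=\lceil\log n\rceil$. At level $h\le L=O(\log n)$, use $n-L+h$ vertices, $N=\lceil4k\log n\rceil+h$ roots, and $\ell=\ell_0+h$.

Lemma 8 holds with $w_G$ in place of $\mu_G$, and $\xi$ may also depend on the set $W$. Its proof needs two inputs, which we now check.

*The bound (7).* Under the planted law, balls converge to the broadcast tree. The number of bad vertices concentrates exponentially by bounded differences, as in Step 1 of Lemma 7. By symmetry, we may take the roots to be an independent uniform sample of the vertices. Degrees are at most $\log n$ except with probability $n^{-\omega(1)}$. So the collision and sampling bounds for (7) apply.

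*The bound on $f_S-\Pi f_S$.* If $\ell_0$ is a large multiple of $\log n$, the union of the resampled blocks is a hole meeting $O(N)$ factors. Then $w(|g-\Pi g|^2)\le B^{O(N)}K^{-\ell}\mathcal E(g)$. Increasing $\ell_0$ makes this coefficient smaller than any required power of $1/n$.

In particular (9) holds.

Now delete a root $v\in I$ and its $\Delta$ factors, and nothing else. Let $\partial$ be its set of neighbours. The event $\Delta>\log n$ contributes $n^{-\omega(1)}$, since $\|f\|^2\le m^2B^\Delta Z_{G'}$.

Otherwise choose $N-1$ new roots from $(W\cup\partial)\setminus v$, including all of $(I\cup S\cup\partial)\setminus v$. The graph $G'$ is independent of the deleted factors. If $U'$ is a hole of $G'$, then $U'\cup\{v\}$ is a hole of $G$. By Jensen's inequality, Lemma 5 applies with $\bar g=E_{\{v\}}g$, $c_1=1/K$ and $c_2=B^\Delta K^{-\ell}$. It gives
$$\|f\|^2\le\Big(1+\varepsilon+\frac{C^{\Delta+1}}K\Big)\,w'\!\Big(\frac{|Q'b|^2}{Q'A}\Big)+C^{\Delta+1}\big(K^{-1}\|b\|'^2+\eta Z_{G'}\big).$$

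We have $|Q'b|\le m\,Q'A$. Splitting according to whether $Q'A\ge1/(1+\varepsilon)$ yields
$$\frac{|Q'b|^2}{Q'A}\le(1+\varepsilon)|Q'b|^2+C\,|Q'(A-1)|^2\,|Q'b|. \tag{16}$$

Call the deletion generic if the neighbours are distinct and lie outside $I\cup S$. Then the expansion $b=b_1+b_2$ and the bound (12) hold as before, without centring. Apply Lemma 8 with $\xi$ proportional to $|Q'(A-1)|^2$. It bounds the expected $w'$-integral of the last term of (16) by $C^{\Delta+1}(\delta^{j-1}\gamma^{-2}X'+\eta)$. This proves (14), without centring and with $\Delta+1$ in place of $d_v$.

Given $\Delta$, a non-generic deletion has probability $O(j\Delta^2/n)$. In that case use
$$\|f\|^2\le C^{\Delta+1}\big(w'(|Q'b|)+\eta Z_{G'}\big).$$
By Lemma 8 for the set $S\setminus\partial$, this has expectation at most $C^{\Delta+1}(\delta^{j-1-k\Delta}+\eta)$. After multiplying by $\gamma^j$ and averaging, the contribution is $O(1/n)$.

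Thus $X_{h+1}\le\rho_1X_h+O(1/n)$, and iteration proves the proposition. ∎

### 6.2 The algorithm

Let $Q$ be the stopping kernel of the walk that uses every set that is a hole for $[N]\cup W_1$, for some $k$-set $W_1$. This kernel does not depend on the next factor $e$. Its cost (15) increases by at most a polynomial factor. By monotonicity of the norm, (3), (5) and Proposition 10,
$$\mathbb E\,w_G(|Q\psi_e-1|^2)=O(1/n). \tag{17}$$

We use Rosenbluth weights [23]. Start from $\sigma\sim\pi^n$ and $\Omega=1$. When a factor $e$ arrives, do the following.

1. Draw $n$ independent samples from $Q(\sigma,\cdot)$, for the graph before $e$ is inserted.
2. Let $\chi$ be the mean of $\psi_e$ over these samples, and multiply $\Omega$ by $\chi$.
3. Replace $\sigma$ by one of the samples, chosen with probability proportional to $\psi_e$. If $\chi=0$, end the run with weight zero.

Since $Q$ preserves $w_G$, induction gives $\mathbb E[\Omega f(\sigma)\mid\text{the arrivals}]=w_{G_s}(f)$ at every time $s$. By (B), the conditional mean of $\chi$ given the past is at most $1+C/n$. By (17), $\mathbb E[\Omega(\chi-1)^2]=O(1/n)$.

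Let $F(x)=x\log(1+x)$. Since $F''(x)\le2/x$,
$$F(x\chi)\le F(x)+xF'(x)(\chi-1)+2x(\chi-1)^2 .$$
Also $0\le xF'(x)\le F(x)+x$. Factors arrive at rate $O(n)$, so
$$\frac{d}{ds}\mathbb EF(\Omega_s)\le C\big(1+\mathbb EF(\Omega_s)\big).$$
Hence $\mathbb EF(\Omega_d)=O(1)$, and $\mathbb E[\Omega_d;\,\Omega_d>\sqrt n]=O(1/\log n)$.

Abort a run if the number of holes, or the duration of any walk, exceeds a large power of $n$. The product of all future weights has conditional mean $O(1)$. So (15), the hole count and Markov's inequality show that aborted runs carry expected weight $O(1/n)$.

Accept a completed run with probability $\Omega/\sqrt n$ if $\Omega\le\sqrt n$, and reject it otherwise. Make at most $n$ attempts. In one attempt, the sub-probability law of an accepted output is $\tilde w/\sqrt n$. Here $\tilde w\le w_G$, and its mass $\tilde Z$ satisfies $\mathbb E[Z_G-\tilde Z]=O(1/\log n)$. Therefore
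$$Z_G\|\nu_G-\mu_G\|_{\rm TV}\le(Z_G-\tilde Z)+Z_Ge^{-\sqrt n\tilde Z}\le2(Z_G-\tilde Z)+n^{-1/2}.$$
This proves the first claim.

For the named problems we use two results of [8] on simple instances. Below the condensation threshold, $Z_G$ converges in law to an almost surely positive variable. Above it, $Z_G\to0$ in probability.

In our range, $\mathbb EF(Z_G)\le\mathbb EF(\Omega_d)=O(1)$, so $Z_G$ is uniformly integrable. Jensen's inequality gives $\mathbb EZ_G\ge1$, and planted instances are simple with probability bounded below. So $Z_G$ cannot tend to zero in probability on simple instances. The reconstruction threshold is therefore at most the condensation threshold. Below it $1/Z_G$ is tight, and Markov's inequality gives the second claim. ∎

## 7. The Viana–Bray model: proof of Theorem 4

Put $\theta=\tanh\beta$. We first work on a fixed graph $H$ with planted disorder. The spins $\sigma$ are uniform, and $J_{uv}=\sigma_u\sigma_v\xi_{uv}$, where the $\xi_{uv}$ are independent signs of mean $\theta$. The posterior given $J$ is the Viana–Bray measure. The law of $J$ has density $Z_G$ relative to uniform signs.

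We also allow a list $O$ of *observations*. Each has the form $\sigma_u\xi$, with an independent sign $\xi$ of mean $\theta$ or $1$. Let $\mathcal D$ be the Glauber form of the posterior given $(J,O)$.

Let $N_\ell(H,v)$ count self-avoiding paths of length $\ell$ from $v$. For a large $C=C(\theta)$, define $T_0=0$ and
$$T_\ell(H,v)=C^{\deg v+1}\Big(1+\sum_{u\sim v}T_{\ell-1}(H-v,u)\Big).$$

**Lemma 11.** *For every $H,O,v,\ell$ there is a channel $\sigma\mapsto Y$, depending on $(J,O)$, with*
$$I(\sigma_v;Y\mid J,O)\le\theta^{2\ell}N_\ell(H,v).$$
*Moreover, for every value of $(J,O)$ and every $g$,*
$$\mathbb E\,\mathrm{Var}(g\mid Y)\le T_\ell(H,v)\,\mathcal D(g).$$

*Proof.* For $\ell=0$ take $Y=\sigma$. Suppose the lemma holds at depth $\ell$.

*A sweep.* Let $z_1,\dots,z_r$ be further observations of vertices $u_1,\dots,u_r$, with noise of mean $\vartheta\in\{\theta,1\}$. Put $\sigma^r=\sigma$. For $i=r,\dots,1$, apply to $\sigma^i$ the channel for $u_i$ with observations $(O,z_{<i})$, obtaining $Y_i$. Then draw $\sigma^{i-1}$ from the posterior given $(J,O,z_{<i},Y_i)$.

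Given $(J,O)$, the pair $(\sigma^i,z_{\le i})$ has the law of $(\sigma,z_{\le i})$. Given also $z_{<i}$, the variables $z_i,\ \sigma^i_{u_i},\ Y_i,\ \sigma^0$ form a Markov chain. A binary symmetric channel of correlation $\vartheta$ contracts mutual information by a factor $\vartheta^2$ [2]. The chain rule gives
$$I(z;\sigma^0\mid J,O)\le\vartheta^2\theta^{2\ell}\sum_iN_\ell(H,u_i). \tag{18}$$
Conditioning on $z_{<i}$ does not increase $\mathcal D(g)$ on average, by the law of total variance. Cauchy–Schwarz then gives
$$\mathbb E\big[(g(\sigma)-g(\sigma^0))^2\mid J,O\big]\le2r\sum_iT_\ell(H,u_i)\,\mathcal D(g). \tag{19}$$

*The induction step.* We split $v$ into one copy per edge, as in Weitz's construction [24]. Let $u_1,\dots,u_r$ be its neighbours. Let $J',O'$ be the couplings and observations that do not involve $v$, and let $O_v$ be the observations of $v$.

The variables $z_i=J_{vu_i}\sigma_v=\sigma_{u_i}\xi_{vu_i}$ are observations on $H-v$ with $\vartheta=\theta$. Run the sweep on $H-v$ and let $Y=\sigma^0$. The pair $(\sigma_v,O_v)$ is independent of $(z,J',O',Y)$, so
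$$I(\sigma_v;Y\mid J,O)\le I(\sigma_v,O_v,z;Y\mid J',O')=I(z;Y\mid J',O').$$
By (18), this is at most $\theta^{2\ell+2}N_{\ell+1}(H,v)$.

For the variance bound, let $\pi_v$ be the law of $\sigma_v$ given $O_v$, and put $\bar g=\mathbb E_{\sigma_v\sim\pi_v}g$. Let $\mu'$ be the posterior on $H-v$ given $(J',O')$. The posterior given $(J,O)$ is within a factor $C^r$ of $\pi_v\otimes\mu'$. Hence
$$\mathbb E(g-\bar g)^2+\mathcal D'(\bar g)\le C^{r+1}\mathcal D(g).$$
By Bayes' rule, the law of $(\sigma_{-v},z)$ given $(J,O)$ is at most $(2/(1-\theta))^r$ times its law given $(J',O')$. Apply (19) to $\bar g$, and use
$$\mathbb E\,\mathrm{Var}(g\mid Y)\le\mathbb E\big(g(\sigma)-\bar g(Y)\big)^2 .$$
This proves the variance bound at depth $\ell+1$. ∎

*Proof of Theorem 4.* Run the sweep over all $n$ vertices, with $O$ empty and $\vartheta=1$. This defines a $\mu$-preserving kernel $\mathcal K_\ell$ from $\sigma$ to $\sigma^0$. Put
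$$\iota_\ell=\sum_\sigma\mu(\sigma)\,\mathrm{KL}\big(\mathcal K_\ell(\sigma,\cdot)\,\|\,\mu\big),\qquad \Gamma_\ell=2n\sum_vT_\ell(H,v).$$

For $H\sim G(n,d/n)$ we have $\mathbb EN_\ell\le d^\ell$. Since $H-v$ is independent of the edges at $v$, we also have $\mathbb ET_\ell\le K^\ell$ for a constant $K>1$. Under uniform signs, (18) gives $\mathbb E[Z_G\,\iota_\ell]\le n(d\theta^2)^\ell$.

Guerra and Toninelli [14] proved that $\log Z_G$ is tight when $d\theta^2<1$. So $Z_G\ge1/n$ with high probability. Fix $\kappa'\in(d\theta^2,1)$. By Markov's inequality and a union bound, with high probability,
$$\iota_\ell\le n^3\kappa'^{\,\ell},\qquad \Gamma_\ell\le n^3(2K)^\ell\qquad\text{for all }\ell.$$

We finish with the local stationarity argument of [18]. Let $f_s=P^s(\sigma,\cdot)/\mu$. Convexity of entropy and the inequality $\mathrm{Ent}f\ge\mathrm{Var}\sqrt f$ give
$$\mathrm{Ent}f_s-\mathrm{Ent}f_{s+1}\ge\tfrac1n\mathcal D\big(\sqrt{f_s}\big).$$
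So the average of $\mathcal D(\sqrt{f_s})$ over $s<t$ and $\sigma\sim\mu$ is at most $n^2/t$. By Cauchy–Schwarz and (19),
$$\|P^s(\sigma,\cdot)-P^s\mathcal K_\ell(\sigma,\cdot)\|_{\rm TV}\le\big(\Gamma_\ell\,\mathcal D(\sqrt{f_s})\big)^{1/2}.$$

By stationarity and Pinsker's inequality, the $\mu$-average of $\|P^s\mathcal K_\ell(\sigma,\cdot)-\mu\|_{\rm TV}$ is at most $\sqrt{\iota_\ell}$. Distance to equilibrium is nonincreasing in time, so
$$\sum_\sigma\mu(\sigma)\|P^t(\sigma,\cdot)-\mu\|_{\rm TV}\le\big(n^2\Gamma_\ell/t\big)^{1/2}+\sqrt{\iota_\ell}.$$
Take $\ell=\lfloor\log t/(2\log 2K)\rfloor$. ∎
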